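\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\QQ}{\mathbf{Q}}\newcommand{\ZZ}{\mathbf{Z}}\newcommand{\RR}{\mathbf{R}}
\newcommand{\PP}{\mathbf{P}}\newcommand{\Ad}{\mathbf{A}}\newcommand{\ee}{\mathbf{e}}
\newcommand{\DD}{\mathcal{D}}\newcommand{\MM}{\mathcal{M}}\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Ch}{Ch}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Card}{Card}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{CURVES OF BOUNDED HEIGHT\\ ON SMOOTH HYPERSURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
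We give an asymptotic formula for the number of curves over $\QQ$ of genus $g$, degree $e\geq\max(2,2g+1)$ and bounded height on any smooth hypersurface of sufficiently large dimension. The proof combines the circle method with geometric invariant theory. In genus zero this establishes the Batyrev--Manin conjecture for the space of rational curves polarized by the Chow form, and the constant is a Tamagawa number.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X\subset\PP^{n-1}_\QQ$ be a smooth hypersurface, defined by an integral form $F$ of degree $d\geq2$. A \emph{curve} will mean a geometrically integral projective curve defined over $\QQ$. We fix integers $g\geq0$ and $e\geq\max(2,2g+1)$, and put
\[ r=e-g,\qquad k=r+1,\qquad R=de+1-g,\qquad a=\frac{nk-dR}{2e}. \]
A curve $C\subset\PP^{n-1}$ of degree $e$ has a Chow form $\Ch_C(u,v)$ of bidegree $(e,e)$, which vanishes when the hyperplanes $u$ and $v$ have a common point on $C$. We normalize it to have coprime integer coefficients. Given any norm $\|\cdot\|$ on real forms of this bidegree, the \emph{height} of $C$ is $H(C)=\|\Ch_C\|$. We shall estimate
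\[ \NN(B)=\Card\left\{C\subset X\ \middle|\ \begin{array}{l}\deg C=e,\ \text{$C$ has geometric genus at least $g$},\\ C\cap\Sigma=\emptyset,\ H(C)\leq B\end{array}\right\} \]
for a suitable small closed subset $\Sigma$ of $X$. For $g=0$ there is no condition on the genus.

Such a curve spans a linear space of dimension at most $r$. When equality holds, it is smooth of genus $g$ and embedded by a complete linear system, and we call it \emph{normal}. Let $\DD$ be the set of normal curves in $\PP^r$. For $D\in\DD$, the forms of degree $d$ vanishing on $D$ make up a subspace $I_D$ of codimension $R$. The condition $F\circ M\in I_D$ on an $n\times k$ matrix $M$, which says that $M(D)\subset X$, is therefore a system of $R$ equations of degree $d$. Let $W_D$ be the variety of its nonsingular solutions of rank $k$.

\begin{thm}\label{main}
There is an absolute constant $\kappa$ with the following property. If $n\geq(de)^{\kappa d}$, there is a closed subset $\Sigma\subset X$, empty if $g\geq1$ or $d=2$, such that
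\[ \NN(B)=cB^a+o(B^a),\qquad c=\sum_{D\in\GL_k(\QQ)\backslash\DD}c_D<\infty . \]
Here $c_D$ is the adelic volume \eqref{cD}. It is positive if and only if $W_D$ has a point over every completion of $\QQ$. The curves projectively equivalent to $D$ contribute $c_DB^a+o(B^a)$.
\end{thm}

\begin{rem}
The set $\Sigma$ is defined in Lemma \ref{sigma}. Its dimension is less than $n/2$ and is bounded in terms of $d$ and $e$.
\end{rem}

In genus zero the series can be summed. Let $\MM$ be the smooth variety parametrizing the rational normal curves $C\subset X$ of degree $e$ with $H^1(C,N_{C/X})=0$. The height defines a Tamagawa measure $\tau$ on $\MM(\Ad)$ (see \S\ref{genus0}). Let $\MM(\Ad)^{\mathrm{Br}}$ be the set of families $(C_v)$ such that $C_v(\QQ_v)=\emptyset$ for an even number of places $v$. This is the Brauer--Manin set of the universal curve, and it is all of $\MM(\Ad)$ when $e$ is odd.

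\begin{thm}\label{main0}
If $g=0$, the constant in Theorem \ref{main} is
\[ c=\frac1{ea}\,\tau\big(\MM(\Ad)^{\mathrm{Br}}\big). \]
It is positive if and only if $\MM(\QQ_v)\neq\emptyset$ for all $v$.
\end{thm}

\begin{rem}
For general $X$, let $K$ be the canonical class of the Kontsevich space $\overline{\MM}_{0,0}(X,e)$, let $\mathcal H$ be the class defining the Chow height, and let $\Delta_i$ be the boundary divisors. By \cite{St},
\[ K+a\mathcal H=\sum_{1\leq i\leq e/2}\Big(\frac{(n-d)i(e-i)}{2e}-2\Big)\Delta_i . \]
The coefficients are positive and the boundary can be contracted (see \cite{CHS}). Thus $B^a$, with no logarithm, is the growth predicted in \cite{BM}. For $g\geq1$ the constant is a sum over polarized curves, of the kind proposed in \cite{BT} for fibrations. We do not estimate the error term or optimize the bound on $n$.
\end{rem}

The corresponding problem for points was solved by Birch \cite{Bi}. The closest earlier result beyond points is due to Brandes \cite{Br}, who counts pairs of vectors of arbitrary sizes spanning a line on $X$. In degree $e\geq2$ the geometry of the space of rational curves is well understood (see \cite{HRS,BV}), and Moriwaki \cite{Mo} gives general bounds for numbers of cycles. To our knowledge, no asymptotic formula was known for curves of degree $e\geq2$ and bounded height on a hypersurface of degree $d\geq3$.

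In Section 2 we write each curve as $M(D)$, where $M$ is a basis of the lattice that it spans. Birch's theorem counts these matrices when $D$ is fixed and the columns of $M$ have comparable lengths, and the difficulty is to control all the other curves. In Section 3 we bound the height of a curve from below by the successive minima of its lattice, following Mumford \cite{Mu} and Soul\'e \cite{So} (see also \cite{Bo,Z}). In genus zero this does not bound the shape of the lattice. We show in Section 4 that a very skew lattice comes from a small nilpotent vector field on the curve, and that its minima then lie close to a geometric progression. Section 5 gives an upper bound for the number of matrices with columns of such lengths. When one column is much shorter than the others, we freeze it outside a closed set, as in \cite{Sc,Mi,Br}, and treat the resulting equations by decreasing degree, as in \cite{BHB,Br}. In Section 6 we sum over $D$. The sum converges because $n$ is large, as does the sum over number fields in \cite{Wi}. Section 7 identifies the constants and completes the proofs.

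\section{Preliminaries}

\subsection{Notation and first properties}

Implied constants may depend on $F$, $e$ and the chosen norm. The letter $A$ denotes a positive number, not always the same, which \emph{depends only on $d$ and $e$} and is at most $(de)^{O(d)}$ with an absolute constant in the exponent. Taking $\kappa$ large, we may assume that $n$ and $a$ exceed each such number that occurs.

The columns of a matrix $M$ are denoted $M_0,M_1,\dots$, and $\vol M=|M_0\wedge M_1\wedge\cdots|$, where $|\cdot|$ is the Euclidean norm. An integral matrix is \emph{primitive} if its columns are a basis of a saturated lattice. For $M$ of size $n\times k$ we write
\[ (F\circ M)(z)=F(z_0M_0+\dots+z_rM_r)=\sum_{|\mu|=d}f_\mu(M)z^\mu . \]
There are $N=\binom{d+r}{d}\leq k^d$ coefficients. We put $\ee(x)=\exp(2\pi ix)$, and $\|x\|$ is the distance from a real number $x$ to $\ZZ$.

By the \emph{trivial bound} we mean that an affine variety of dimension $\delta$, defined by equations of bounded degree, has $O(P^\delta)$ integral points of size at most $P\geq1$, uniformly in the equations \cite[Lemma 3.1]{Bi}.

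On a smooth curve of genus at least $g$, a line bundle of degree $s$ with $j+1$ independent sections satisfies
\begin{equation}\label{cliff} s\geq\min(2j,j+g), \end{equation}
by the theorems of Clifford and Riemann--Roch. Since $e\geq2g+1$, this gives the assertions of the introduction about the span of a curve. Normal curves are projectively normal by Castelnuovo's theorem, so $I_D$ has codimension $R$.

\subsection{Heights of curves}

Let $C$ be a curve of degree $e$ spanning a projective space of dimension $m$. Let $\Lambda\subset\ZZ^n$ be the corresponding saturated lattice, and let $1\leq P_0\leq\dots\leq P_m$ be its successive minima. Each basis $M$ of $\Lambda$ determines a curve $D\subset\PP^m$ with $C=M(D)$. As $M$ extends to a basis of $\ZZ^n$, the form
\[ (M\cdot D)(u,v)=\Ch_D(uM,vM) \]
has coprime coefficients. Hence $H(C)=\|M\cdot D\|$.

We call $M$ \emph{reduced} if $\prod|M_i|\ll\vol M$. There is always a reduced basis with $|M_i|\asymp P_i$. If $M$ is reduced, the image of the unit ball under $u\mapsto uM$ is comparable to the box with sides $|M_i|$. Therefore
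\begin{equation}\label{weight}
\|M\cdot D\|\asymp\max_{\mu,\nu}|c_{\mu\nu}|\prod_i|M_i|^{\mu_i+\nu_i},\qquad\text{where }\Ch_D=\sum c_{\mu\nu}u^\mu v^\nu .
\end{equation}
We write $|D|=\max|c_{\mu\nu}|$.

\begin{lemma}\label{crude}
Let $m\leq e$. There are $O(V^n)$ lattices in $\ZZ^n$ of rank $m+1$ and determinant at most $V$. There are $O(T^{e^3})$ curves $D\subset\PP^m$ of degree $e$ with $|D|\leq T$.
\end{lemma}
\begin{proof}
The first statement is due to Schmidt \cite{Sm}. Two distinct curves of degree $e$ have at most $e^2$ common points, as one sees by projecting to a plane. A curve is thus determined by any $e^2+1$ of its points, and the curves form a family of dimension at most $(m-1)(e^2+1)<e^3$. We apply the trivial bound to the cone of their Chow forms.
\end{proof}

\subsection{The varieties $W_D$ and the set $\Sigma$}

\begin{lemma}\label{rank}
Every nontrivial linear combination of the $f_\mu$ has singular locus of codimension at least $n$.
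\end{lemma}
\begin{proof}
Write the combination as $\xi(F\circ M)$, and choose a linear form $\ell(z)$ with $\xi(\ell^d)\neq0$. On the $n$-dimensional space of matrices $z\mapsto\ell(z)x$, it equals $\xi(\ell^d)F(x)$. Its singular locus is a cone which meets this space only at $0$.
\end{proof}

Consequently the Jacobian matrix of the equations of $W_D$ has rank $R$ outside a set of codimension at least
\[ n-R+1>R(R+1)(d-1)2^{d-1}. \]
This is the hypothesis of Birch's theorem \cite{Bi}, which we use in the following form; see \cite[Theorem 1.2]{BHB} for the congruence conditions. Let $\tau_{D,v}$ be the Leray measure on $W_D(\QQ_v)$ attached to a choice of $R$ integral equations.

\begin{prop}[Birch]\label{birch}
Let $w$ be a bounded function of bounded support on $\RR^{n\times k}$, continuous $\tau_{D,\infty}$-almost everywhere. Let $\Omega_p\subset\ZZ_p^{n\times k}$ be open and compact, with equality for almost all $p$. Then
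\[ \lim_{P\to\infty}P^{dR-nk}\sum_{\substack{M\in\ZZ^{n\times k},\ F\circ M\in I_D\\ M\in\Omega_p\ \forall p}}w(M/P)=\int w\,d\tau_{D,\infty}\prod_p\tau_{D,p}(\Omega_p), \]
and the product converges absolutely.
\end{prop}

For a vector $u$, define the polar forms $G_{j,u}$ by $F(u+ty)=\sum_jG_{j,u}(y)t^j$.

\begin{lemma}\label{sigma}
Let $\rho\geq1$. Let $\Sigma$ be the set of $u\in X$ such that, for some $j$ with $2\leq j<d$, the singular locus of $G_{j,u}$ has codimension less than $\rho$. Then $\Sigma$ is closed, and its affine cone has dimension less than $\rho$.
\end{lemma}
\begin{proof}
Closedness follows from semicontinuity of fibre dimension. Since $\nabla G_{j,u}(u)=\binom{d-1}{j-1}\nabla F(u)$, the cone $\{(u,y)\mid\nabla G_{j,u}(y)=0\}$ meets the diagonal only at $0$. It therefore has dimension at most $n$, while its fibres over the points in question have dimension greater than $n-\rho$.
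\end{proof}

For $g=0$ we use this set, with the value $\rho\leq A$ fixed in \S\ref{proofupper}. For $g\geq1$ we put $\Sigma=\emptyset$.

\section{First step}

In this section we compare the height of a curve with its lattice.

\begin{prop}\label{stab}
Let $C$ have degree $e$ and geometric genus at least $g$.
\begin{enumerate}
\item If $C$ is not normal, then $\det\Lambda\ll H(C)^{\frac k{2e}-\frac1{2e^2}}$.
\item If $C$ is normal, then $\det\Lambda\ll H(C)^{\frac k{2e}}$.
\item If $C$ is normal and $g\geq1$, then $(P_r/P_0)^{\frac1{2e^2}}\det\Lambda\ll H(C)^{\frac k{2e}}$.
\end{enumerate}
\end{prop}

Write $C=M(D)$ with $|M_i|\asymp P_i$, and put $l_i=\log P_i\geq0$. Let $\LL_i$ be the span of the coordinates $z_i,\dots,z_m$ on $D$. Let $s_i$ be the degree of its moving part on the normalization of $D$, so that $s_0=e$ and $s_m=0$. Let $\varphi$ be the least concave nonincreasing function on $[0,e]$ with $\varphi(s_i)\geq l_i$ for all $i$, and put $I=\int_0^e\varphi$.

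\begin{lemma}\label{chow}
We have $\log H(C)\geq2I-O(1)$.
\end{lemma}
\begin{proof}
Give $z_i$, $u_i$ and $v_i$ the weight $l_i$. Let $w$ be the largest weight of a monomial occurring in $\Ch_D$. By \eqref{weight}, $\log H(C)\geq w-O(1)$. Let $S(t)$ be the largest total weight of a monomial basis for the part of degree $t$ of the coordinate ring of $D$. Mumford's formula \cite[Proposition 2.11]{Mu} (see also \cite{EF}) states that $S(t)/t^2\to w/2$. Choosing monomials in order of decreasing weight gives
\[ S(t)=t\int_0^\infty\delta_t(y)\,dy, \]
where $\delta_t(y)$ is the dimension of the span of the monomials of degree $t$ and weight at least $ty$.

We work over $\overline\QQ$. For $i<m$, the quotient $f$ of two general elements of $\LL_i$ has degree $s_i$. For some $b$, the space $\LL_0^b$ contains $s_i$ elements linearly independent over $\overline\QQ(f)$. Hence $\dim\LL_0^b\LL_i^t\geq s_it$ for all $t$, and this is also true for $i=m$. We also have Hopf's inequality $\dim\LL\LL'\geq\dim\LL+\dim\LL'-1$. It follows that, for $p_i\geq0$ with $\sum p_i=1$, the product $\prod_i\LL_0^b\LL_i^{\lfloor p_it\rfloor}$ has dimension at least $t\sum p_is_i-o(t)$. Thus
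\[ \liminf_{t\to\infty}\delta_t(y)/t\geq\sum p_is_i\qquad\text{whenever }y<\sum p_il_i . \]
The region under the graph of $\varphi$ consists of the points dominated by a convex combination of the $(s_i,l_i)$. Fatou's lemma now gives $w/2\geq I$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stab}]
We have $\log\det\Lambda\leq\sum l_i$. Put $t_j=je/r$. By \eqref{cliff}, $s_{m-j}\geq t_j$, so that $l_{m-j}\leq\varphi(t_j)$. Also $l_0\leq\varphi(e)$ and $l_m=\varphi(0)$.

Let $h$ be the largest excess of $\varphi$ over its chord on $[0,e]$. Concavity gives $I\geq\frac e2(\varphi(0)+\varphi(e)+h)$. The trapezoid rule then gives
\begin{equation}\label{trap}
\sum_{j=0}^r\varphi(t_j)\leq\frac reI+\frac{\varphi(0)+\varphi(e)}2\leq\frac keI-\frac h2 .
\end{equation}
With Lemma \ref{chow}, this proves 2.

If $m<r$, the term $\varphi(t_{r-1})$ is not needed to bound $\sum l_i$. This term is at least $\varphi(0)/r\geq I/e^2$, which proves 1.

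Finally let $m=r$ and $g\geq1$. Then $r\geq2$ and $s_{r-1}\geq2\geq t_1+1/r$. The number $\delta=\varphi(t_1)-\varphi(2)\geq0$ satisfies $\delta+h\geq(\varphi(0)-\varphi(e))/e^2$. By \eqref{trap},
\[ \sum l_i\leq\frac keI-\frac h2-\delta-(\varphi(e)-l_0)\leq\frac keI-\frac{l_r-l_0}{2e^2}.\qedhere \]
\end{proof}

\section{Second step}

We now choose bases adapted to a normal curve. In genus zero the lattice can be arbitrarily skew, but the curve then has many such bases.

\begin{prop}\label{red}
Let $C$ be normal, and suppose that $H(C)\leq T(\det\Lambda)^{2e/k}$ with $T\geq2$. There are a power of two $\lambda\geq1$, a curve $D\in\DD$ with $|D|\ll T^A$, and at least $\lambda$ bases $M$ of $\Lambda$ such that
\[ C=M(D),\qquad |M_i|\ll T^AP_0\lambda^i,\qquad P_i\geq P_0\lambda^i\qquad(0\leq i\leq r). \]
If $\lambda>1$, then $g=0$, the vector $M_0$ represents a point of $C$, and $D$ is \emph{triangular}: it has a point at which each $z_i$ vanishes to order exactly $i$.
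\end{prop}

If $P_r/P_0\ll T^A$, we may take $\lambda=1$ and a reduced basis, since \eqref{weight} gives $|D|\ll H(C)P_0^{-2e}\ll T^A$. By Proposition \ref{stab}, this settles the case $g\geq1$.

For the rest of the section let $g=0$, so that $r=e$. We regard $\Ch_C$ as an element of the lattice $\Sym^e\Lambda\otimes\Sym^e\Lambda$. Let $\mathfrak g\subset\End(\Lambda_\QQ)$ be the Lie algebra of its stabilizer. Over $\overline\QQ$, the stabilizer of $C$ is generated by the scalars and by $\SL_2$ acting irreducibly. So $\mathfrak g$ is a form of $\mathfrak{sl}_2$.

\begin{lemma}\label{lie}
The lattice $\mathfrak g\cap\End(\Lambda)$ has determinant $O(T^{k^2})$.
\end{lemma}
\begin{proof}
Rescale the metric so that $\det\Lambda=1$. This does not change the metric on $\End(\Lambda)$, which has determinant $1$, and $\Ch_C$ now has norm $O(T)$. The linear map $E\mapsto E\cdot\Ch_C$ has kernel $\mathfrak g$, rank $k^2-3$ and norm $O(T)$. If $\Gamma$ is the image of $\End(\Lambda)$, we deduce that
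\[ \det(\mathfrak g\cap\End(\Lambda))\cdot\det\Gamma\ll T^{k^2-3}. \]

The exterior product of a basis of $\Gamma$ is a nonzero integral vector in a fixed representation of $\SL_k$. It is fixed by $\SL_2$, whose image lies in no proper parabolic subgroup. By Kempf's theorem \cite{K}, the stabilizer of a nonzero unstable vector lies in a proper parabolic subgroup, so our vector is semistable. Hence one of a fixed finite set of integral homogeneous invariants of positive degree is a nonzero integer at this vector. Since $\det\Lambda=1$, that invariant may be computed in an orthonormal basis. This gives $\det\Gamma\gg1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{red}]
Let $E_1,E_2,E_3$ realize the successive minima $\ell_1\leq\ell_2\leq\ell_3$ of $\mathfrak g\cap\End(\Lambda)$ for the operator norm. By Lemma \ref{lie}, $\ell_1\ell_2\ell_3\ll T^{k^2}$. The trace form is nondegenerate on $\mathfrak g$, and $\mathrm{tr}(E_iE_j)$ is an integer of size at most $k\ell_i\ell_j$. In particular $\ell_3\gg1$.

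The products of at most $e$ elements of $\mathfrak g$ span $\End(\Lambda_\QQ)$. Indeed, over $\overline\QQ$ their span is $\mathfrak{sl}_2$-stable and contains the powers $1,E,\dots,E^e$ of a nonzero nilpotent $E$, which are the highest weight vectors of $\End(\Sym^e)=\bigoplus_{j\leq e}\Sym^{2j}$. Applying such products of the $E_i$ to a shortest vector, we get
\begin{equation}\label{spread} P_e\ll\ell_3^eP_0 . \end{equation}
If $\ell_1\ell_2\geq1/k$, then $P_e/P_0\ll T^A$ and we are done.

Suppose that $\ell_1\ell_2<1/k$. Then $\mathrm{tr}(E_1^2)=\mathrm{tr}(E_1E_2)=0$. So $E_1$ is nilpotent with a single Jordan block, and $E_1,E_2$ span a Borel subalgebra. As $E_1$ is primitive, $[E_2,E_1]=\beta E_1$ for an integer $\beta$ with $0<|\beta|\leq2\ell_2$. The eigenvalues of $E_2$ are $\beta(e/2-i)$ for $0\leq i\leq e$.

Let $\lambda$ be the largest power of two not exceeding $1/\ell_1$. The kernel of $E_1^i$ has dimension $i$, so $E_1^i$ is nonzero on some vector of $\Lambda$ of length at most $P_i$. Therefore $P_i\geq P_0\lambda^i$.

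Applying $\prod_{i<e}(2E_2-\beta(e-2i))$ to a suitable vector of length at most $P_e$, we obtain an eigenvector $x_e\in\Lambda$ of $E_2$ with eigenvalue $-\beta e/2$ and $|x_e|\ll\ell_2^eP_e$. The vectors $x_i=E_1^{e-i}x_e$ are linearly independent, and by \eqref{spread}
\[ |x_i|\ll(\ell_1\ell_2\ell_3)^e\ell_1^{-i}P_0\ll T^AP_0\lambda^i . \]
Since $\det\Lambda\gg\prod_iP_0\lambda^i$, they generate a sublattice of index $J\ll T^A$. Being a lowest weight vector, $x_e$ represents a point of $C$. So $C$ is the closure of its orbit under $\exp(sE_1)$, and is parametrized by
\[ t\longmapsto\sum_{i=0}^e\frac{t^i}{(e-i)!}\,x_i . \]

The lattice $\Lambda$ has a basis $M_i=\sum_{j\leq i}b_{ji}x_j$ with $b_{ji}\in J^{-1}\ZZ\cap[0,1]$. This basis satisfies the required bounds, and $M_0$ is proportional to $x_0$. The corresponding curve $D$ is the image of $t\mapsto(t^i/(e-i)!)_i$ under the inverse of the triangular matrix $(b_{ji})$. It is triangular, and $|D|\ll T^A$.

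Finally, let $s\in e!\,\ZZ$ with $|s|\leq e!\,\lambda$. Then $\exp(sE_1)$ is an automorphism of $\Lambda$ of norm $O(1)$ which preserves $C$. The bases $\exp(sE_1)M$ are distinct and have the same properties, with the same $D$.
\end{proof}

\section{Third step}

This section is devoted to the following upper bound. It is essential that the exponent of $\Theta$ is independent of $n$, and that the exponent of $\lambda$ is less than $1$. We write $U^\mu=\prod U_i^{\mu_i}$.

\begin{prop}\label{upper}
Let $U_0,\lambda,V\geq1$ and $U_i=U_0\lambda^i$, with $\lambda=1$ if $g\geq1$. Suppose that $\Theta=U_0\cdots U_r/V\geq1$. Let $\mathcal S$ be the set of $M\in\ZZ^{n\times k}$ such that $|M_i|\leq U_i$ for all $i$, $0<\vol M\leq V$ and, if $\lambda>1$, $M_0$ represents a point of $X\setminus\Sigma$. Then, uniformly in the form $\Phi$,
\[ \Card\{M\in\mathcal S\mid F\circ M=\Phi\}\ll\Theta^A\lambda^{1/2}V^n\prod_{|\mu|=d}U^{-\mu}. \]
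\end{prop}

\begin{cor}\label{upperD}
Let $D\in\DD$, and suppose that $\lambda=1$ or that $D$ is triangular. Then, uniformly in $D$,
\[ \Card\{M\in\mathcal S\mid F\circ M\in I_D\}\ll\Theta^A\lambda^{1/2}V^{n-dR/k}. \]
\end{cor}
\begin{proof}
Choose a set $\mathcal B$ of $R$ monomials linearly independent modulo $I_D$. When $\lambda>1$, we do so by taking one monomial for each order of vanishing $\sum i\mu_i=0,1,\dots,de$. In either case
\[ \prod_{\mu\in\mathcal B}U^\mu=(U_0\cdots U_r)^{dR/k}\geq V^{dR/k}. \]
A form in $I_D$ is determined by its coefficients outside $\mathcal B$, and $f_\mu(M)\ll U^\mu$. So there are $O(\prod_{\mu\notin\mathcal B}U^\mu)$ forms $\Phi$ to consider.
\end{proof}

\subsection{A Weyl inequality}

We consider polynomials in at most $k$ blocks of variables $y_i\in\ZZ^m$, where $m\leq n$. If $G$ is a form of degree $|\mu|$ in $m$ variables, $G^{[\mu]}$ denotes the coefficient of $t^\mu$ in $G(\sum t_iy_i)$. For $K\geq1$, we say that $G$ has \emph{type $(K,\rho)$} if its coefficients are integers of size at most $K$ and its singular locus has codimension at least $\rho$.

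\begin{lemma}\label{weyl}
Let $\phi$ be a real polynomial of degree at most $j$, where $2\leq j\leq d$. Suppose that for some $\mu$ with $|\mu|=j$, its part of multidegree $\mu$ is $\beta G^{[\mu]}$, with $G$ of type $(K,\rho)$. Let each coordinate of $y_i$ run over an interval of length at most $Z_i$, and put $S=\prod_iZ_i^{-m}\sum_y\ee(\phi(y))$. If $1\leq L\leq\min Z_i$, one of the following holds:
\begin{enumerate}
\item $S\ll L^{-\rho/2^j}$;
\item there is an integer $0<q\ll KL^{j-1}$ with $\|q\beta\|\ll L^{j-1}Z^{-\mu}$.
\end{enumerate}
\end{lemma}
\begin{proof}
List the blocks with multiplicities $\mu$, so that the corresponding lengths are $Z_1'\leq\dots\leq Z_j'$. For $h=(h_1,\dots,h_{j-1})$ put $\Gamma_s(h)=\partial_{h_1}\cdots\partial_{h_{j-1}}\partial_sG$. Weyl differencing in the first $j-1$ listed blocks leaves a linear phase. Its coefficients in the last listed block are $\beta\Gamma_s(h)$. Summing over that block and applying Cauchy's inequality once more, we get
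\[ |S|^{2^j}\ll(Z_1'\cdots Z_{j-1}')^{-m}\sum_{|h_l|_\infty\leq Z_l'}\ \prod_{s=1}^m\min\big(1,(Z_j'\|\beta\Gamma_s(h)\|)^{-2}\big). \]

Let $n(H_1,\dots,H_{j-1};\delta)$ count the $h$ with $|h_l|_\infty<H_l$ for all $l$ and $\|\beta\Gamma_s(h)\|<\delta$ for all $s$. Cut $(\RR/\ZZ)^m$ into cubes of side comparable to, and less than, $1/(3Z_j')$. Taking differences of vectors $h_1$ for which $(\beta\Gamma_s(h))_s$ lies in the same cube, we see that the sum above is
\[ \ll n\big(3Z_1',\dots,3Z_{j-1}';1/(3Z_j')\big). \]
No logarithm appears, because $\sum i^{-2}$ converges.

The forms $\Gamma_s$ are a symmetric system of linear forms in each $h_l$. For such a system, Davenport's lemma \cite[Lemma 12.6]{D} says that, if $H_l\delta\leq1$, we may replace $(H_l,\delta)$ by $(L,\delta L/H_l)$ at the cost of a factor $O((H_l/L)^m)$. The condition holds at each stage since $Z_l'\leq Z_j'$. Thus
\[ |S|^{2^j}\ll L^{-m(j-1)}\,n(L,\dots,L;L^{j-1}Z^{-\mu}). \]

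If some $\Gamma_s(h)$ is nonzero for a tuple counted here, we obtain 2. Otherwise all these tuples lie in the cone $\Gamma_1=\dots=\Gamma_m=0$. This cone meets the diagonal in the singular locus of $G$, so it has codimension at least $\rho$, and the trivial bound gives 1.
\end{proof}

\subsection{The circle method}

\begin{lemma}\label{circle}
There is $A_0\leq A$ with the following property. Let $0<\eta\leq1$, $Y\geq1$ and $Y^\eta\leq Y_i\leq Y$. Let $p_\mu$ be at most $N$ integral polynomials, indexed by distinct multidegrees with $2\leq|\mu|\leq d$. Suppose that:
\begin{enumerate}
\item each nonconstant monomial of $p_\mu$ has multidegree $\nu\leq\mu$ and coefficient of size at most $K\prod_i Y_i^{\mu_i-\nu_i}$;
\item the part of multidegree $\mu$ of $p_\mu$ is $G_\mu^{[\mu]}$, where $G_\mu$ has type $(K,\rho)$ and $\rho\geq A_0/\eta$.
\end{enumerate}
Then the proportion of integral points of $\prod_i[1,Y_i]^m$ at which all the $p_\mu$ vanish is
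\[ \ll K^{A_0/\eta}\prod_\mu Y^{-\mu},\qquad\text{where }Y^\mu=\prod_iY_i^{\mu_i}. \]
\end{lemma}
\begin{proof}
Let $S(\alpha)$ be the mean value of $\ee(\sum\alpha_\mu p_\mu(y))$ on the box. The proportion is at most $\int|S(\alpha)|\,d\alpha$, taken over the torus. Put
\[ b=dN(2d)^d,\qquad A_0=2^{d+1}\cdot6bdN,\qquad\sigma=\rho/2^{d+1}, \]
and let $L_0$ be a large constant. Suppose that $L\geq L_0$, $(KL)^{3b}\leq Y^\eta$ and $|S(\alpha)|\geq L^{-\sigma}$. We claim that there are $Q\leq(KL)^b$ and integers $q$, $a_\mu$ such that, for all $\mu$,
\begin{equation}\label{major} 1\leq q\leq Q,\qquad|\alpha_\mu-a_\mu/q|\leq QY^{-\mu}. \end{equation}

We argue by descending induction on $j$. Suppose that \eqref{major} holds for $|\mu|>j$; for $j=d$ we take $q=Q=1$. Split the box into residue classes modulo $q$ and into boxes with sides at most $Y_i/(QK)$ in block $i$. Put $Z_i=Y_i/(qQK)$, so that $Z_i\geq L$. On one of the pieces the exponential sum is $\gg L^{-\sigma}\prod Z_i^m$.

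On this piece $\sum_{|\mu|>j}a_\mu p_\mu/q$ is constant modulo $1$. By hypothesis 1, each derivative of multi-order $\nu\neq0$ of $\sum_{|\mu|>j}(\alpha_\mu-a_\mu/q)p_\mu$ is $O(QKY^{-\nu})$. Partial summation therefore removes all the terms with $|\mu|>j$, at the cost of a constant factor and of passing to a smaller box.

Write $y=y^*+qy'$. The remaining phase has degree at most $j$ in $y'$. For $|\mu|=j$, its part of multidegree $\mu$ is $q^j\alpha_\mu G_\mu^{[\mu]}$. The first alternative of Lemma \ref{weyl} is impossible when $L_0$ is large. We obtain integers $0<q_\mu\leq KL^d$ with
\[ \|q_\mu q^j\alpha_\mu\|\leq(Q^2KL)^dY^{-\mu}. \]
So \eqref{major} holds for $|\mu|\geq j$, with $q^j\prod q_\mu$ and $Q^{2d}(KL)^{dN}$ in place of $q$ and $Q$. Throughout the $d-1$ steps we have $Q\leq(KL)^b$, which proves the claim.

It follows that the set where $|S(\alpha)|\geq L^{-\sigma}$ has measure
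\[ \ll(KL)^{b(2N+1)}\prod_\mu Y^{-\mu}. \]
If $(KL_0)^{6b}>Y^\eta$, the lemma is trivial, because $\prod Y^\mu\leq Y^{dN}\ll K^{6bdN/\eta}$. Otherwise the estimate applies for $L_0\leq L\leq L_1=Y^{\eta/(6b)}$. We have $\sigma>b(2N+1)$ and $L_1^{-\sigma}\leq Y^{-dN}$, so summation over dyadic values of $L$ completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{upper}}\label{proofupper}

In the definition of $\Sigma$ we take $\rho=2kA_0+2$. Put $\delta=1/(4A_1)$, where $d\leq A_1\leq A$ is the exponent in \eqref{frozen} below, which depends only on $d$, $e$ and $A_0$.

The columns of $M\in\mathcal S$ generate one of $O(V^n)$ lattices, and each of these has $O(U_r^{k^2})$ bases in $\mathcal S$. Since $\prod U^\mu\leq U_r^{dN}$, this proves the proposition when $\Theta\geq U_r^{\delta/(4k)}$. We assume from now on that $\Theta<U_r^{\delta/(4k)}$.

If each column $M_i$ of $M\in\mathcal S$ is moved by $O(U_i/\Theta)$, then $\vol M$ changes by $O(V)$. The matrix thus stays in a region
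\[ \Omega=\{M\in\RR^{n\times k}\mid|M_i|\ll U_i,\ \vol M\ll V\}. \]
Let $h_i$ be the distance from $M_i$ to the span of the preceding columns. Integration over $M_i$ contributes
\[ \ll U_i^i\,h_i^{n-i-1}\,dh_i\ll U_i^{k-1}h_i^{n-k}\,dh_i . \]
As $\prod h_i\ll V$, the slice $\Omega_u$ on which $M_0=u\neq0$ has volume $\ll(V/|u|)^{n-k}\prod_{i\geq1}U_i^k$. Integrating or summing over $u$, we find
\begin{equation}\label{volume}
\operatorname{meas}\Omega\ll\Theta^kV^n,\qquad\sum_{u\in\ZZ^n\setminus0}\operatorname{meas}\Omega_u\ll\Theta^kV^n .
\end{equation}
The same bounds hold for the numbers of integral points, provided that $U_i\geq\Theta$ for each column that varies.

\medskip
\emph{Case 1: $U_0<\lambda^\delta$.} Here $\lambda>1$ and $U_r\leq\lambda^k$. For $i\geq1$ put $Y_i=U_i/(\Theta U_0^d)$, so that $\lambda^{1/2}\leq Y_i\leq\lambda^k$. Fix $M_0=u$. Choose a standard basis vector $\varepsilon$ with $\nabla F(u)\cdot\varepsilon\neq0$. Choose also an integral $n\times(n-1)$ matrix $\Pi$, with entries $O(U_0^{d-1})$, whose columns span the hyperplane $\nabla F(u)^\perp$.

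To a solution $M$, and to integral $y_i\in[1,Y_i]^{n-1}$ and $t_i\in[1,Y_i]$, we attach the integral point $M^*\in\Omega_u$ defined by
\[ M_i=M_i^*+t_i\varepsilon+\Pi y_i\qquad(i\geq1). \]
The numbers $\nabla F(u)\cdot M_i$ are coefficients of $\Phi$, so $M^*$ determines the $t_i$. The $y_i$ must then satisfy the equations $f_\mu(M)=\Phi_\mu$ for $\mu_0\leq d-2$.

These equations, indexed by $(\mu_1,\dots,\mu_r)$, have the shape required in Lemma \ref{circle}, with $K\ll(\Theta U_0)^{2d^2}$ and with the forms $G_{j,u}\circ\Pi$, where $j=d-\mu_0$. Restriction to a hyperplane lowers the codimension of a singular locus by at most $2$. Since $u\notin\Sigma$ and $G_{d,u}=F$, the lemma applies with $\eta=1/(2k)$.

We now count the triples $(M,y,t)$ according to $M^*$, and sum over $u$ using \eqref{volume}. The number of solutions is
\begin{equation}\label{frozen}
\ll\Theta^kV^n\cdot\prod_{i\geq1}Y_i^{-1}\cdot K^{2kA_0}\prod_{\mu_0\leq d-2}\ \prod_{i\geq1}Y_i^{-\mu_i}\ll(\Theta U_0)^{A_1}V^n\prod_{|\mu|=d}U^{-\mu}.
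\end{equation}
This suffices, because $U_0^{A_1}\leq\lambda^{1/4}$.

\medskip
\emph{Case 2: $U_0\geq\lambda^\delta$.} Here $U_r\leq U_0^{k/\delta}$ and $\Theta\leq U_0^{1/4}$. For all $i\geq0$ put $Y_i=U_i/\Theta$, so that $U_r^{\delta/(2k)}\leq Y_i\leq U_r$. Write $M_i=M_i^*+y_i$ with $y_i\in[1,Y_i]^n$ and $M^*\in\Omega$. Lemma \ref{circle} applies to the polynomials $f_\mu(M^*+y)-\Phi_\mu$, with $G_\mu=F$, $K\ll\Theta^d$ and $\eta=\delta/(2k)$, since $n\geq A_0/\eta$. Counting the pairs $(M,y)$ and using \eqref{volume}, we find $O(\Theta^AV^n\prod U^{-\mu})$ solutions. \qed

\section{Fourth step}

We now deduce the existence of the limit in Theorem \ref{main}.

\subsection{The negligible curves}

By Proposition \ref{stab}, Lemma \ref{crude} and \eqref{weight}, the number of curves counted by $\NN(B)$ which are not normal is
\begin{equation}\label{nonnormal} \ll B^{\frac{nk}{2e}-\frac n{2e^2}+e^3}=o(B^a). \end{equation}
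For a normal curve $C$, let $T(C)\geq2$ be the least power of two such that $H(C)\leq T(C)(\det\Lambda)^{2e/k}$. Let $\lambda(C)$ be given by Proposition \ref{red}.

\begin{lemma}\label{tail}
The number of normal curves counted by $\NN(B)$ with $T(C)=T$ and $\lambda(C)=\lambda$ is $O(T^{-1}\lambda^{-1/2}B^a)$.
\end{lemma}
\begin{proof}
Let $V$ be the power of two with $V/2<\det\Lambda\leq V$. Then $V\ll(B/T)^{k/(2e)}$, by minimality if $T>2$ and by Proposition \ref{stab} if $T=2$. Since $\prod_iP_0\lambda^i\ll V$, the bases in Proposition \ref{red} belong to the set $\mathcal S$ of Proposition \ref{upper}, for some $U_0\asymp T^AV^{1/k}\lambda^{-r/2}$ independent of $C$. In particular $\Theta\ll T^A$.

There are $O(T^A)$ possible curves $D$, and each $C$ arises from at least $\lambda$ bases. By Corollary \ref{upperD}, the number of curves is
\[ \ll\sum_V\lambda^{-1}T^A\lambda^{1/2}V^{n-dR/k}\ll T^{A-a}\lambda^{-1/2}B^a . \]
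We may assume that $a\geq A+1$.
\end{proof}

\subsection{The main term}

For real $n\times k$ matrices of rank $k$, put
\[ \omega_0(M)=\max\Big(0,\,1-\frac{\prod|M_i|}{C_k\vol M}\Big),\qquad\omega(M)=\frac{\omega_0(M)}{\sum_{\gamma\in\GL_k(\ZZ)}\omega_0(M\gamma)}, \]
where $C_k$ is so large that every lattice has a basis with $\omega_0>0$. The sum is locally finite. So $\omega$ is continuous, invariant under scaling and supported on reduced bases, and $\sum_\gamma\omega(M\gamma)=1$. We put $\omega=0$ on matrices of smaller rank.

Let $\psi$ be a continuous nonincreasing function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $J\geq1$ define
\[ \omega_J(M)=\omega(M)\,\psi\Big(\frac{\max|M_i|}{J\min|M_i|}\Big),\qquad
\NN_J(B)=\sum_{\substack{D\in\DD\\|D|\leq J}}\ \sum_{\substack{M\text{ primitive}\\F\circ M\in I_D,\ \|M\cdot D\|\leq B}}\omega_J(M). \]
Let $\sigma_p(D)$ be the $\tau_{D,p}$-measure of the set of matrices primitive over $\ZZ_p$.

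\begin{lemma}\label{trunc}
We have $\NN_J(B)=c(J)B^a+o(B^a)$, where
\[ c(J)=\sum_{|D|\leq J}\ \int_{\|M\cdot D\|\leq1}\omega_J\,d\tau_{D,\infty}\prod_p\sigma_p(D). \]
The terms for which $M(D)$ meets $\Sigma$ contribute $o(B^a)$.
\end{lemma}
\begin{proof}
Fix $D$ and $J$, and put $P=B^{1/(2e)}$, so that $B^a=P^{nk-dR}$. By \eqref{weight}, the restriction of $\omega_J$ to $\{\|M\cdot D\|\leq1\}$ has bounded support. Its discontinuities lie in $\{0\}\cup\{\|M\cdot D\|=1\}$, which is a null set by homogeneity. Proposition \ref{birch} therefore evaluates the sum if primitivity is imposed only at the primes $p\leq z$.

Suppose that $M$ has rank $k$ and size $O(P)$, and is not primitive at $p$. Then $(M_i+\sum_{j<i}b_jM_j)/p$ is integral for some $i$ and some integers $0\leq b_j<p$. Replacing $M_i$ by this vector, we write $M=M'\gamma$ with $O(p^k)$ possibilities for $\gamma$. We have $|M_j'|\ll P$, $\vol M'\ll P^k/p$ and $F\circ M'\in I_{\gamma D}$. By Corollary \ref{upperD} with $\lambda=1$, the number of such $M$ is
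\begin{equation}\label{sieve} \ll p^A(P^k/p)^{n-dR/k}\ll p^{-2}B^a . \end{equation}
Letting $z\to\infty$ proves the first assertion.

By Lemma \ref{sigma}, the matrices for which $M(D)$ meets $\Sigma$ lie in a subvariety of codimension at least $n-\rho>dR$. The trivial bound proves the second assertion.
\end{proof}

Each normal curve $C\subset X$ with $H(C)\leq B$ has total weight between $0$ and $1$ in $\NN_J(B)$. Suppose that $T(C)\leq L$ and $\lambda(C)\leq L$. By Proposition \ref{red}, $P_r/P_0$ is bounded in terms of $L$. By \eqref{weight}, so is $|D|$ for every basis in the support of $\omega$. The weight of $C$ is then exactly $1$, once $J$ is large in terms of $L$. For such $J$, the estimate \eqref{nonnormal} and Lemmas \ref{tail} and \ref{trunc} give
\[ c(J)\leq\liminf_{B\to\infty}\frac{\NN(B)}{B^a}\leq\limsup_{B\to\infty}\frac{\NN(B)}{B^a}\leq c(J)+O(L^{-1/2}). \]
By monotone convergence, $\NN(B)/B^a$ tends to the finite limit
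\begin{equation}\label{const}
c=\sum_{D\in\DD}\ \int_{\|M\cdot D\|\leq1}\omega\,d\tau_{D,\infty}\prod_p\sigma_p(D).
\end{equation}
The same argument applies when $D$ is restricted to one orbit of $\GL_k(\QQ)$.

\section{Conclusion and interpretation of the constants}

\subsection{The contribution of one polarized curve}

Fix $D\in\DD$, and let $G\subset\GL_k$ be its stabilizer, which acts freely on $W_D$. Let $W_D(\Ad)$ be the restricted product of the $W_D(\QQ_v)$ with respect to the primitive matrices. We give it the measure $\tau_D=\prod_v\tau_{D,v}$. Put $H(M)=\prod_v\|M_v\cdot D\|_v$, using the maximum of the coefficients at the finite places.

For $\gamma\in\GL_k(\QQ)$, the map $M\mapsto M\gamma^{-1}$ identifies $W_D$ with $W_{\gamma D}$. By the product formula it preserves both the measure and $H$. Let $\omega_\Ad(M)$ be $\omega(M_\infty)$ if all the $M_p$ are primitive, and $0$ otherwise. Since $\GL_k$ has class number one,
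\[ \sum_{\gamma\in\GL_k(\QQ)}\omega_\Ad(M\gamma^{-1})=1 . \]
The orbit of $D$ therefore contributes to \eqref{const} the amount
\begin{equation}\label{cD}
c_D=\int_{H\leq1}\ \sum_{\gamma}\omega_\Ad(M\gamma^{-1})\,d\tau_D
=\tau_D\big(\{M\in W_D(\Ad)\mid H(M)\leq1\}/G(\QQ)\big),
\end{equation}
where $\gamma$ runs over representatives of $\GL_k(\QQ)/G(\QQ)$.

Clearly $c_D=0$ if some $W_D(\QQ_v)$ is empty. Otherwise all the local densities in Proposition \ref{birch}, taken without congruence conditions, are positive. Comparing that proposition with \eqref{sieve}, we see that the integral matrices which are not primitive have $\tau_{D,p}$-measure $O_D(p^{-2})$. Hence $\sum_p|\sigma_p(D)-1|<\infty$, and $\tau_D$ is a nonzero measure. Scaling $M_\infty$ shows that $c_D>0$. This completes the proof of Theorem \ref{main}.

\subsection{The Tamagawa number in genus zero}\label{genus0}

Let $g=0$. The differential of the equations of $W_D$ at $M$ has cokernel $H^1(C,N_{C/X})$, where $C=M(D)$. So $W_D\to\MM$ is a $G$-torsor. The image of $W_D(\QQ_v)$ consists of the curves isomorphic to $D$ over $\QQ_v$.

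The group $G$ multiplies $\Ch_D$ by a character $\chi$, equal to $t^{2e}$ on a scalar $t$. Characters of $G$ are determined by their values on scalars. Hence $G(\QQ_v)$ multiplies $\tau_{D,v}$ by $|\chi|_v^a$, and the measure $\|M\cdot D\|_v^{-a}\tau_{D,v}$ is invariant. Dividing it by the Haar measure of an invariant $\QQ$-rational volume form on $G$, we get a measure on the image of $W_D(\QQ_v)$.

These are the local measures $\tau_v$ of Peyre \cite{P}. Indeed, the Leray form and the form on $G$ identify $\omega_\MM^{-2e}$ with the $2ea$-th power of the Chow line bundle, and so give it a metric. All the curves $D$ are equivalent over $\overline\QQ$, so this identification depends on $D$ only through a rational constant. By the product formula, the Tamagawa measure
\[ \tau=\tau_\infty\prod_p\Big(1-\frac1p\Big)\tau_p \]
is independent of $D$. We consider it on the restricted product $\MM(\Ad)$ of the $\MM(\QQ_v)$ with respect to the curves whose reduction is a rational normal curve. The image $\MM(\Ad)_D$ of $W_D(\Ad)$ is the set of families everywhere locally isomorphic to $D$.

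Write $\chi=\chi_0^m$ with $m>0$, where $\chi_0$ generates the character group of $G$. There are two cases; for the Tamagawa numbers $\tau(G)$ see \cite{We}.
\begin{itemize}
\item If $e$ is odd, then $D\simeq\PP^1$, $G\simeq\GL_2$, $m=e$ and $\tau(G)=1$.
\item If $e$ is even, then $D$ is isomorphic to an arbitrary conic, $G\simeq\mathbf G_m\times\operatorname{Aut}D$, $m=2e$ and $\tau(G)=2$.
\end{itemize}
Integrating \eqref{cD} along the fibres $G(\Ad)/G(\QQ)$, we obtain in both cases
\[ c_D=\tau(\MM(\Ad)_D)\,\tau(G)\int_0^1t^{ma}\,\frac{dt}t=\frac1{ea}\,\tau(\MM(\Ad)_D). \]
Two curves of $\DD$ are equivalent under $\GL_k(\QQ)$ exactly when they are isomorphic. Conics over $\QQ$ are classified by the set of places where they have no point, and this can be any finite set of even cardinality. So the sets $\MM(\Ad)_D$ partition $\MM(\Ad)^{\mathrm{Br}}$, which gives the formula in Theorem \ref{main0}.

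It remains to show that $c>0$ when all the $\MM(\QQ_v)$ are nonempty. For odd $e$ this follows from Theorem \ref{main}, so let $e$ be even. By Lemma \ref{rank}, Birch's theorem applies also to the full system $F\circ M=0$ of $N$ equations. Its local densities tend to $1$, so it has a nonsingular solution over $\QQ_p$ for every large $p$. We may take this solution of rank $k$, because the matrices of smaller rank have codimension $n-r>N$. It then lies in $W_D(\QQ_p)$ for every $D$.

Choose a point of $\MM(\QQ_v)$ at each of the finitely many remaining places. There is a conic over $\QQ$ isomorphic at these places to the chosen curves, since the parity condition can be met at a large prime. For the corresponding $D$ we have $c_D>0$. This completes the proof of Theorem \ref{main0}.

\end{document}
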